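\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}

\title[$L^1$ norms of quasimodes in nonpositive curvature]{Sharp $L^1$ bounds for quasimodes of polynomial width on nonpositively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the concentration of quasimodes of the Laplacian on a compact $d$-dimensional manifold of nonpositive sectional curvature. We show that a quasimode $\psi$ of frequency $\lambda$ and width $\eta$ satisfies
$$\|\psi\|_{L^1}\geq c\,(\lambda\eta)^{-\frac{d-1}{4}}\|\psi\|_{L^2}\qquad\text{for all }\lambda^{-\delta}\leq\eta\leq1,$$
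with $\delta=\delta(d)>0$. This bound is sharp, and it was known for $\eta\geq1/\log\lambda$. It improves the Sogge--Zelditch bound for eigenfunctions by a power of $\lambda$. We also obtain such an improvement on every manifold without conjugate points and on every Riemannian product.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact smooth Riemannian manifold without boundary, of dimension $d\geq2$, and put $n:=d-1$. For $\lambda\geq2$ and $0\leq\eta\leq1$, we call $\psi\in H^2(M)$ a \emph{$(\lambda,\eta)$-quasimode} if
$$\|(\Delta+\lambda^2)\psi\|_2\leq3\lambda\eta\|\psi\|_2 .$$
Eigenfunctions correspond to $\eta=0$. Any function whose $\sqrt{-\Delta}$-spectrum lies in $[\lambda-\eta,\lambda+\eta]$ is a $(\lambda,\eta)$-quasimode. A small ratio $\|\psi\|_1/\|\psi\|_2$ means that $\psi$ lives on a set of small volume. Sogge and Zelditch~\cite{SZ} proved the universal bound
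\begin{equation}\label{universal}\|\psi\|_1\geq c\,\lambda^{-n/4}\|\psi\|_2 \end{equation}
(see also~\cite[\S1]{HS2} for quasimodes in the above sense). It is attained by the highest weight spherical harmonics.

Blair and Sogge~\cite{BS} showed that eigenfunctions never attain~\eqref{universal} in nonpositive curvature. Hezari and Rivi\`ere~\cite{HR} obtained logarithmic gains in negative curvature. The best results are due to Huang and Sogge~\cite{HS1,HS2}. In nonpositive curvature, they proved
\begin{equation}\label{HSbound}\|\psi\|_1\geq c\,(\lambda\eta)^{-n/4}\|\psi\|_2\qquad\text{for spectral windows of width }\eta\geq1/\log\lambda ,\end{equation}
and showed that this is optimal on flat manifolds. In negative curvature they gained an arbitrary power of $\log\lambda$, and asked how much more is true (see also~\cite[\S2]{So2}).

The restriction $\eta\geq1/\log\lambda$ is the usual one in this subject: the wave group is controlled globally only up to the Ehrenfest time, which is of order $\log\lambda$. To our knowledge, polynomial gains have been obtained on compact manifolds only in special situations, such as tori~\cite{BD,GM}, surfaces with a rotational symmetry~\cite{Ch} and Hecke eigenfunctions~\cite{HH}.

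\subsection{Polynomially thin windows}

Our main result extends~\eqref{HSbound} to polynomial widths, with no loss.

\begin{theo}\label{t:main} For every $d\geq2$ there is $\delta=\delta(d)>0$ with the following property. If $M$ has nonpositive sectional curvature, there is $c>0$ such that every $(\lambda,\eta)$-quasimode with $\lambda^{-\delta}\leq\eta\leq1$ satisfies
$$\|\psi\|_1\geq c\,(\lambda\eta)^{-n/4}\|\psi\|_2 .$$
In particular, eigenfunctions satisfy $\|\psi\|_1\geq c\,\lambda^{-n(1-\delta)/4}\|\psi\|_2$.
\end{theo}

The bound is attained throughout this range on flat manifolds~\cite[\S3]{HS2}. It is also attained on any product $M_0\times\R/2\pi\mathbb{Z}$: take $\psi=e^{i\lambda\theta}\phi(x)$ with $\lambda\in\mathbb{N}$ and $\phi$ a bump function of radius $C(\lambda\eta)^{-1/2}$. These examples show that an argument which applies to quasimodes of width $1/\log\lambda$ cannot give a power gain in nonpositive curvature.

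Theorem~\ref{t:main} is a case of a bound in terms of Jacobi fields. For $\rho\in SM$, let $D(\rho,s)$ be the linearized geodesic flow in the normal directions. Let $\Theta(\rho,s)$ be the volume density in polar coordinates (see section~\ref{s:classical}). Define
$$\Theta_*(t):=\inf_{\rho\in SM}\sup_{0\leq s\leq t}\Theta(\rho,s),\qquad D_*(t):=\inf_{\rho\in SM}\sup_{0\leq s\leq t}\|D(\rho,s)\| .$$

\begin{theo}\label{t:ncp} Suppose that $M$ has no conjugate points. There is $c>0$ such that, with the same $\delta$, every $(\lambda,\eta)$-quasimode satisfies
$$\|\psi\|_1\geq c\,\lambda^{-n/4}\min\{\Theta_*(c/\eta),\lambda^{n\delta}\}^{1/4}\|\psi\|_2 .$$
Moreover $\Theta_*(t)\geq c\,t^{n/2}$ for $t\geq1$. Hence eigenfunctions satisfy $\|\psi\|_1\geq c\,\lambda^{-n(1-\delta)/4}\|\psi\|_2$.
\end{theo}

In nonpositive curvature $\Theta(\rho,s)\geq s^n$, so theorem~\ref{t:main} follows. In negative curvature $\Theta_*$ grows exponentially, and a power is gained already at width $1/\log\lambda$. If one does not ask for a sharp exponent, conjugate points can be allowed.

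\begin{theo}\label{t:general} Let $M$ be any compact manifold such that $D_*(t)\geq c_1t^\beta$ for all $t\geq1$, with $c_1,\beta>0$. For every $b>0$ there are $c,\delta'>0$ such that every $(\lambda,\eta)$-quasimode with $\eta\leq\lambda^{-b}$ satisfies
$$\|\psi\|_1\geq c\,\lambda^{-n/4+\delta'}\|\psi\|_2 .$$
\end{theo}

The assumption holds with $\beta=1$ if every geodesic carries a parallel normal Jacobi field $E(s)$, since $sE(s)$ is then a Jacobi field too. This covers all products $M_1\times M_2$ of manifolds of positive dimension, and all compact symmetric spaces of rank at least $2$. Some assumption is needed, because the Gaussian beams on a stable closed geodesic~\cite{Ra} attain~\eqref{universal}.

The main idea comes from Rivi\`ere's work on the entropy of semiclassical measures~\cite{GR1,GR2}. He replaces the Ehrenfest time by a stopping time: each geodesic is followed until the integral of the unstable Riccati solution reaches a threshold. He then combines the dispersive estimate at that time with an uncertainty principle. In nonpositive curvature~\cite{GR2}, he bounds the Riccati solution from below by a small constant, so that the stopping time stays logarithmic. We impose no such bound. We stop when $\Theta$ reaches a small power of $\lambda$. This takes a logarithmic time on some geodesics and a polynomial time on others, and the semiclassical approximation is valid in both cases. The role of the uncertainty principle is played by the inequality $|\langle A\psi,\psi\rangle|\leq\|A\|_{L^1\to L^\infty}\|\psi\|_1^2$. We apply it to an operator $A$ that sends each point in a single direction, up to its own stopping time.

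\begin{rema} The exponent $\delta$ is small and we have not optimized it. We do not claim that the resulting exponent is optimal for exact eigenfunctions, and we obtain no new upper bound on $\|\psi\|_p$ for $p>2$.
\end{rema}

\subsection{Organization of the article}

Section~\ref{s:classical} contains the facts on Jacobi fields that we need and the definition of the stopping time. In section~\ref{s:proof}, we deduce the theorems from two propositions. The first is a dispersive estimate along one geodesic, proved in section~\ref{s:disp}. The second says that a function with nearly minimal $L^1$ norm is carried by few geodesics, and is proved in section~\ref{s:few}. The appendices state the known results that we use.

We write $h:=\lambda^{-1}$. The constants in $\lesssim$ and $O(\cdot)$ never depend on $\lambda$, $\eta$ or $\psi$, and $o(1)$ tends to $0$ uniformly as $\lambda\to\infty$.

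\section{Classical setting of the article}\label{s:classical}

\subsection{Jacobi fields}

Let $\gamma$ be the geodesic issued from $\rho\in SM$, and let $E_1,\dots,E_n$ be a parallel orthonormal frame of its normal bundle. In this frame the Jacobi equation reads $J''+K(s)J=0$, with $K(s)$ symmetric and uniformly bounded. Let $Y,Z$ be the matrix solutions with $Y(0)=Z'(0)=0$ and $Y'(0)=Z(0)=I$. Then
$$D(\rho,s):=\begin{pmatrix}Z(s)&Y(s)\\Z'(s)&Y'(s)\end{pmatrix}\in\mathrm{Sp}(2n,\R),\qquad\Theta(\rho,s):=|\det Y(s)| .$$
A matrix solution $J$ is \emph{Lagrangian} if the columns of $\binom{J}{J'}$ span a Lagrangian plane.

\begin{lemm}\label{l:transv} On any $M$, there are $\ell_0,c>0$ with the following property. For every Lagrangian solution $J$ along any geodesic and every $s_0$, there is an interval of length $\ell_0$ in $[s_0+1,s_0+2]$ on which
$$|\det J|\geq c\,\det\big(J^TJ+J'^TJ'\big)(s_0)^{1/2}.$$
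\end{lemm}
\begin{proof} Multiply $J$ on the right by a constant matrix so that the columns of $\binom{J}{J'}(s_0)$ are orthonormal. The data at time $s_0$ then range over a compact set. The zeros of $\det J$ are isolated, so the maximum of $|\det J|$ on $[s_0+1,s_0+2]$ is bounded from below. The derivative of $\det J$ is bounded there, and the lemma follows.
\end{proof}

We may decrease $\ell_0$, and we take it much smaller than $1$ and than the injectivity radius.

\subsection{Riccati equation}

In the rest of this section, $M$ has no conjugate points. We use the following bound of Green and Eberlein~\cite{Eb}: if $K\geq-k_0^2$, a symmetric solution of $B'+B^2+K=0$ on $(0,\infty)$ satisfies $\|B(s)\|\leq k_0\coth(k_0s)$. The next lemma collects standard consequences (compare~\cite{Bo}).

\begin{lemm}\label{l:riccati} Uniformly in $\rho$ and for $1\leq s\leq s'\leq s+1$,
$$\|D(\rho,s)\|\lesssim\Theta(\rho,s),\qquad\Theta(\rho,s')\asymp\Theta(\rho,s),\qquad\int_1^\infty\Theta(\rho,s)^{-2/n}ds\lesssim1 .$$
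\end{lemm}
\begin{proof} The matrix $B=Y'Y^{-1}$ is bounded for $s\geq1$. This gives the second claim, and shows that $\|Y^{-1}\|$ varies by a bounded factor on unit intervals.

Put $W=Y^{-1}Z$. The Wronskian identity gives $W'=-(Y^TY)^{-1}$. For fixed $s$, the solution $J=Z-YW(s)$ vanishes at $s$, so it is invertible on $(-\infty,s)$. It satisfies $J(0)=I$ and $J'(0)=-W(s)$. The Riccati bound in reversed time shows that $W(s)$ is bounded for $s\geq1$. Hence
$$\int_1^\infty\operatorname{tr}(Y^TY)^{-1}ds\lesssim1 .$$
The third claim follows, since $n\Theta^{-2/n}\leq\operatorname{tr}(Y^TY)^{-1}$. We also get $\|Y^{-1}\|\lesssim1$, and therefore $1\lesssim\|Y\|\lesssim\Theta$. The first claim now follows from $Y'=BY$, $Z=YW$ and $Z'=BYW-(Y^T)^{-1}$.
\end{proof}

The lemma implies $\Theta_*(t)\gtrsim t^{n/2}$ for $t\geq1$.

\subsection{The stopping time}

Let $\Lambda_0$ be the maximum of $\Theta$ on $SM\times[0,1]$. For $\Lambda>\Lambda_0$, define the measurable function
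$$\tau(\rho):=\inf\{s\geq0:\Theta(\rho,s)\geq\Lambda\}.$$
By lemma~\ref{l:riccati},
\begin{equation}\label{stop}1\leq\tau\lesssim\Lambda^2,\qquad\|D(\rho,\cdot)\|\lesssim\Lambda\ \text{ on }[0,\tau+1],\qquad\Theta(\rho,\cdot)\gtrsim\Lambda\ \text{ on }[\tau,\tau+1].\end{equation}
If $\Lambda\leq\Theta_*(t)$, then $\tau\leq t$ everywhere.

\section{Proof of the theorems}\label{s:proof}

We normalize $\|\psi\|_2=1$. Let $U(s):=\exp\big(\tfrac{ish}{2}(\Delta+\lambda^2)\big)$ and $\psi':=\frac h2(\Delta+\lambda^2)\psi$. Then $\|\psi'\|_2\leq\frac32\eta$, and
\begin{equation}\label{duhamel}\langle U(\tau)f,\psi\rangle-\langle f,\psi\rangle=i\int_0^\tau\langle f,U(-s)\psi'\rangle\,ds\qquad(f\in L^2(M)).\end{equation}

\subsection{Slices and wave packets}

Let $\cT=\chi(\sqrt{-\Delta}-\lambda)$ be the operator of appendix~\ref{a:osc}. Since $|\chi(\mu-\lambda)-1|\lesssim|\mu^2-\lambda^2|/\lambda$, we have
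\begin{equation}\label{reprod}\|\cT\psi-\psi\|_2+\|\cT^*\psi-\psi\|_2\lesssim\eta .\end{equation}
As in~\cite[\S2]{BS}, we cut the kernel of $\cT$ into finitely many pieces indexed by $i$. In each piece, $x$ and $y$ range over two small balls of diameter less than $\ell_0$. We choose coordinates $y=(z,a)\in\R^n\times\R$ in which the geodesics joining the two balls cross the slices $\{a=\text{const}\}$ almost orthogonally. Then
\begin{equation}\label{slices}\cT f=\sum_i\int S_{i,a}\big(f(\cdot,a)\big)\,da+O_{L^2}(h\|f\|_2),\qquad S_{i,a}g(x)=\lambda^{n/2}\int e^{i\lambda\varphi(x,z)}A(x,z)g(z)\,dz .\end{equation}
Here $\varphi(x,z)=\operatorname{dist}(x,(z,a))$, and $A$ has uniformly bounded derivatives. We usually write $S$ for $S_{i,a}$. These operators are uniformly bounded from $L^2(\R^n)$ to $L^2(M)$.

We call $(z,\xi)$ \emph{admissible} if $\xi=-\partial_z\varphi(x,z)$, where $x$ and $(z,a)$ lie in fixed slight enlargements of the two balls. Such a pair determines the geodesic from $(z,a)$ through $x$, and $\xi$ is the restriction of its initial covector to the slice. Crossing data on different slices are related by uniformly bi-Lipschitz maps.

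Fix a real $\omega\in C_c^\infty((-1,1)^n)$ with $\sum_{j\in\mathbb{Z}^n}\omega(z-j)^2=1$. For $w=(z_w,\xi_w)\in\sqrt h\,\mathbb{Z}^{2n}$, put
$$e_w(z):=(2\pi)^{-n/2}h^{-n/4}e^{i\lambda\xi_w\cdot(z-z_w)}\omega\big((z-z_w)/\sqrt h\big).$$
By Fourier series, these functions form a Parseval frame:
$$g=\sum_w\langle g,e_w\rangle e_w,\qquad\sum_w|\langle g,e_w\rangle|^2=\|g\|_2^2,\qquad\Big\|\sum_wc_we_w\Big\|_2^2\leq\sum_w|c_w|^2 .$$

\subsection{Two estimates}

To a geodesic we attach the equation
\begin{equation}\label{quad}i\partial_sv=\tfrac12\big(-\Delta_u+\langle K(s)u,u\rangle\big)v,\qquad u\in\R^n .\end{equation}
We use the norms $\|p\|_{\Sigma^k}:=\sum_{|\mu|+|\mu'|\leq k}\|u^\mu\partial^{\mu'}p\|_2$. Both of the following propositions hold on any $M$.

\begin{prop}\label{p:disp} There is an integer $k=k(d)\geq n$ with the following property. Let $(z,\xi)$ be admissible, let $p\in\mathcal{S}(\R^n)$, and put
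$$g(z'):=e^{i\lambda\xi\cdot(z'-z)}p\big((z'-z)/\sqrt h\big).$$
There are an interval $I\subset(0,1)$ of length at most $\ell_0$, and a solution $v$ of~\eqref{quad} along the geodesic of $(z,\xi)$, with $\|v(0)\|_1\lesssim\|p\|_1$ and $\|v(0)\|_{\Sigma^k}\lesssim\|p\|_{\Sigma^k}$. For all $\tau\geq0$, all $\Lambda\geq\sup_{[0,\tau+1]}\|D\|$ and all $\psi$ with $\|\psi\|_2=1$, they satisfy
$$|\langle U(\tau)Sg,\psi\rangle|\lesssim\|\psi\|_1\sup_{s\in\tau+I}\|v(s)\|_\infty+h^{\frac{n+1}4}(1+\tau)\Lambda^k\|p\|_{\Sigma^k}.$$
\end{prop}

\begin{prop}\label{p:few} Fix $0<\alpha\leq(100d^2)^{-1}$, and put $R:=\lambda^\alpha$ and $r:=R\sqrt h$. Let $\lambda$ be large, and suppose that $\|\psi\|_2=1$ and
\begin{equation}\label{small}\|\psi\|_1\leq R^{1/8}h^{n/4}.\end{equation}
For each $i$, there are a family $\Gamma_i$ of $O(R^{4d^2})$ geodesic segments and, for each $a$, a set $\cH_{i,a}$ of $O(R^{5d^2})$ admissible indices, depending measurably on $a$, such that:
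\begin{enumerate}
\item $\sum_{w\notin\cH_{i,a}}|\langle\psi,S_{i,a}e_w\rangle|^2=o(1)$, uniformly in $a$;
\item each $w\in\cH_{i,a}$ is within $O(r)$ of the data with which some $\gamma\in\Gamma_i$ crosses the slice $a$.
\end{enumerate}
\end{prop}

We now prove theorem~\ref{t:ncp}. The number $\alpha$ will be fixed in terms of $d$, and $\delta:=\alpha/(2n)$. Put
$$t:=c_0/\eta,\qquad\Lambda:=\min\{\Theta_*(t),R^{1/2}\},$$
where $c_0$ is a small constant. We must show that $\|\psi\|_1\gtrsim h^{n/4}\Lambda^{1/4}$. By~\eqref{universal}, we may assume that $\lambda$ is large and that $\Lambda>\Lambda_0$. Then $t>1$, so $\eta<c_0$. We may also assume~\eqref{small}, since otherwise there is nothing to prove.

\subsection{One direction at each point}

Fix $i$ and put $\kappa:=R^{9d^2}\sqrt h$. For $y=(z,a)$, let
$$\cH(y):=\{w\in\cH_{i,a}:|z-z_w|\leq r\}.$$
Let $X_i$ be the set of points $y$ for which $|\xi_w-\xi_{w'}|>\kappa/2$ for some $w,w'\in\cH(y)$.

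\begin{lemm}\label{l:cross} One has $\|\psi\|_{L^2(X_i)}\lesssim\eta+o(1)$.
\end{lemm}
\begin{proof} If $y\in X_i$, two segments of $\Gamma_i$ pass within $O(r)$ of $y$, and their directions there differ by $\gtrsim\kappa$. These segments are short and have nearly the same orientation, so they separate at a linear rate $\gtrsim\kappa$. For a given pair of segments, such points $y$ therefore lie in a ball of radius $O(r/\kappa)$. Thus $X_i$ is covered by $O(R^{8d^2})$ balls of radius $O(R^{1-9d^2})$.

By~\eqref{slices}, $\cT^*\psi$ is, up to $O(h)$, a finite sum of functions which are bounded in $L^\infty_aL^2_z$ in their own charts. Each of them has mass $O(\varrho)$ on a ball of radius $\varrho$. Hence $\|\cT^*\psi\|_{L^2(X_i)}^2\lesssim R^{1-d^2}+h^2$, and we conclude by~\eqref{reprod}.
\end{proof}

Let $G_i$ be the set of points $y\notin X_i$ in the support of the piece $i$ for which $\cH(y)\neq\emptyset$. For $y\in G_i$, let $\xi(y)$ be the covector $\xi_w$ of the first $w\in\cH(y)$ in the lexicographic order. Fix a real even $m\in C_c^\infty(\R^n)$ equal to $1$ on the unit ball, and define
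$$B_ag(z):=\one_{G_i}(y)\Big[m\Big(\frac{-ih\partial-\xi(y)}{\kappa}\Big)g\Big](z)=\one_{G_i}(y)\langle g,k_y\rangle,\qquad y=(z,a).$$
Explicitly,
\begin{equation}\label{ky}k_y(z')=h^{-n/2}e^{i\lambda\xi(y)\cdot(z'-z)}p\big((z'-z)/\sqrt h\big),\qquad p(\zeta)=R^{9d^2n}\,\check m(R^{9d^2}\zeta),\end{equation}
where $\check m$ is the inverse Fourier transform of $m$. The modulus $|k_y(z')|$ is a fixed function of $z-z'$ with integral $O(1)$. So $B_a$ is uniformly bounded on $L^2(\R^n)$, although $\xi(y)$ is only measurable.

\begin{lemm}\label{l:ident} One has
$$\sum_i\int_{G_i}\psi(y)\langle Sk_y,\psi\rangle\,dy=1+O(\eta)+o(1).$$
\end{lemm}
\begin{proof} By~\eqref{reprod} and~\eqref{slices},
$$1=\sum_i\int\langle\psi(\cdot,a),g_{i,a}\rangle\,da+O(\eta+h),\qquad g_{i,a}:=S_{i,a}^*\psi .$$
Write $g_{i,a}=g^\sharp+g^\flat$, where $g^\sharp$ is the part of the frame expansion indexed by $\cH_{i,a}$. By proposition~\ref{p:few}, $\|g^\flat\|_2=o(1)$.

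We claim that $g^\sharp(z)=B_ag^\sharp(z)+O(h^\infty)$ at every point $y=(z,a)\notin X_i$ of the support. If $\cH(y)$ is empty, both terms vanish. Otherwise, let $w\in\cH_{i,a}$. If $w\in\cH(y)$, the multiplier equals $1$ within $\kappa/2$ of $\xi_w$, and the semiclassical Fourier transform of $e_w$ is negligible outside that ball. If $w\notin\cH(y)$, then $e_w(z)=0$, and $k_y$ is negligible on the support of $e_w$. This proves the claim.

Consequently $g_{i,a}=B_ag_{i,a}+o_{L^2}(1)$ off $X_i$, while $B_ag_{i,a}=0$ on $X_i$. The contribution of $X_i$ is controlled by lemma~\ref{l:cross}. Finally,
$$\int\langle\psi(\cdot,a),B_ag_{i,a}\rangle\,da=\int_{G_i}\psi(y)\langle Sk_y,\psi\rangle\,dy .\qedhere$$
\end{proof}

\subsection{Applying the stopping time}

For $y\in G_i$, let $\tau(y)\leq t$ be the stopping time of the geodesic determined by $(z,\xi(y))$. By~\eqref{duhamel},
$$\int_{G_i}\psi(y)\big(\langle U(\tau(y))Sk_y,\psi\rangle-\langle Sk_y,\psi\rangle\big)dy=i\int_0^{\sup\tau}\langle f_s,U(-s)\psi'\rangle\,ds,$$
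where
$$f_s:=\int_{G_i\cap\{\tau>s\}}\psi(y)\,Sk_y\,dy=\int S_{i,a}B_a^*\big((\one_{\{\tau>s\}}\psi)(\cdot,a)\big)\,da .$$
The second expression shows that $\|f_s\|_2\lesssim1$, however $\tau$ varies with $y$. The difference above is therefore $O(\eta\sup\tau)=O(c_0)$. We fix $c_0$ small. Lemma~\ref{l:ident} then gives, for large $\lambda$,
\begin{equation}\label{crucial}\frac12\leq\sum_i\int_{G_i}|\psi(y)|\,\big|\langle U(\tau(y))Sk_y,\psi\rangle\big|\,dy .\end{equation}

\subsection{The conclusion}

The profile $p$ in~\eqref{ky} satisfies $\|p\|_1\lesssim1$ and $\|p\|_{\Sigma^k}\lesssim R^{9d^2(k+n)}$. By~\eqref{stop} and~\eqref{B2}, the solution $v$ of proposition~\ref{p:disp} satisfies $\|v(s)\|_\infty\lesssim\Lambda^{-1/2}$ for $s\in[\tau(y),\tau(y)+1]$. That proposition and~\eqref{stop} give
$$\big|\langle U(\tau(y))Sk_y,\psi\rangle\big|\lesssim h^{-n/2}\Lambda^{-1/2}\|\psi\|_1+h^{\frac{1-n}4}\Lambda^{k+2}R^{9d^2(k+n)}.$$
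We insert this in~\eqref{crucial}, and use~\eqref{small} and $\Lambda\leq R$ in the second term:
$$1\lesssim h^{-n/2}\Lambda^{-1/2}\|\psi\|_1^2+h^{1/4}R^{k+3+9d^2(k+n)}.$$
Choose $\alpha=\alpha(d)$ so small that the last term tends to $0$. Then $\|\psi\|_1\gtrsim h^{n/4}\Lambda^{1/4}$. This proves theorem~\ref{t:ncp}, and hence theorem~\ref{t:main}.\qed

\subsection{Manifolds with conjugate points}

We now prove theorem~\ref{t:general}. We may assume that $\beta\leq1$ and $b\leq1/(4k+4)$, and by~\eqref{universal} that $\lambda$ is large. Put $t:=\lambda^{b/2}$ and $\Lambda:=c_1t^\beta$. Suppose that~\eqref{small} holds for some small $\alpha$, to be chosen.

Fix $w\in\cH_{i,a}$. Let $\tau_0\leq t$ be the first time at which $\|D\|=\Lambda$ along the geodesic of $w$. We can write
$$D(\tau_0)=O_1\operatorname{diag}(\sigma_1,\dots,\sigma_n,\sigma_1^{-1},\dots,\sigma_n^{-1})O_2,$$
with $O_1,O_2$ orthogonal and symplectic, and $\sigma_j\geq1$. So there is a Lagrangian solution $J$ with orthonormal initial data and
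$$\det(J^TJ+J'^TJ')(\tau_0)^{1/2}=\sigma_1\cdots\sigma_n\geq\Lambda .$$

Apply proposition~\ref{p:disp} to $g=h^{n/4}e_w$. By lemma~\ref{l:transv}, there is $\tau\in[\tau_0,\tau_0+2]$ such that $|\det J|\gtrsim\Lambda$ on $\tau+I$. By~\eqref{B3}, $\|v(s)\|_\infty\lesssim\Lambda^{-1/2}$ on this interval. Also $\|D\|\lesssim\Lambda$ on $[0,\tau+1]$. With~\eqref{duhamel} and~\eqref{small}, we obtain
$$|\langle\psi,Se_w\rangle|\lesssim R^{1/8}\Lambda^{-1/2}+h^{1/4}t\Lambda^k+t\eta\lesssim R^{1/8}\lambda^{-b\beta/4}.$$
There are $O(R^{5d^2})$ such indices. If $\alpha$ is small in terms of $b\beta$ and $d$, proposition~\ref{p:few} then gives $\|S_{i,a}^*\psi\|_2=o(1)$ for all $i$ and $a$. Thus $\|\cT^*\psi\|_2=o(1)$, which contradicts~\eqref{reprod}. So~\eqref{small} fails, and the theorem holds with $\delta'=\alpha/8$.\qed

\section{Proof of the dispersive estimate}\label{s:disp}

We prove proposition~\ref{p:disp} with Gaussian beams in Fermi coordinates~\cite{Ra}. As in~\cite{CR}, the errors are measured by the linearized flow, and they grow only linearly with time.

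Let $\gamma$ be the geodesic of $(z,\xi)$, and put $F(s,x'):=\exp_{\gamma(s)}\big(\sum_jx'_jE_j(s)\big)$ for $|x'|<r_0$. For $r_0$ small, $F$ is an embedding when $s$ ranges over any interval of length $2\ell_0$. The pulled back metric has bounded derivatives of all orders, uniformly in $s$ and $\gamma$. We write $x'=\sqrt h\,u$.

\subsection{The initial state}

Changing variables in~\eqref{slices} gives
\begin{equation}\label{Sg}Sg(x)=\int e^{i\lambda(\varphi(x,z+\sqrt h\zeta)+\sqrt h\,\xi\cdot\zeta)}A(x,z+\sqrt h\zeta)\,p(\zeta)\,d\zeta .\end{equation}
The part of the phase that is linear in $\zeta$ is $\zeta\cdot(\partial_z\varphi(x,z)+\xi)/\sqrt h$. The rest has gradient $O(|\zeta|)$ and bounded higher derivatives in $\zeta$. Integrating by parts, we get for every $N$
\begin{equation}\label{decay}|Sg(x)|\lesssim_N\big(1+|\partial_z\varphi(x,z)+\xi|/\sqrt h\big)^{-N}\|p\|_{\Sigma^{k_N}},\end{equation}
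with $k_N$ depending only on $N$ and $d$. This holds whether or not $(z,\xi)$ is admissible. In the admissible case, $|\partial_z\varphi(x,z)+\xi|$ is comparable to the distance from $x$ to the initial segment of $\gamma$.

Let $\Phi$ be the quadratic form~\eqref{Phi}. For $s$ in the range of the kernel and $s'$ near $0$, the second variation formula gives
$$\operatorname{dist}\big(F(s,x'),F(s',x'')\big)=s-s'+\Phi(s,x',x'')+O(|(x',x'',s')|^3).$$
The point $(z',a)$ of the slice has Fermi coordinates
$$s'=\xi\cdot(z'-z)-q(z'-z)+O(|z'-z|^3),\qquad x''=L(z'-z)+O(|z'-z|^2).$$
Here $q$ is a bounded quadratic form, and $L$ and $L^{-1}$ are bounded by transversality. So at $x=F(s,\sqrt hu)$, the integrand of~\eqref{Sg} equals
$$\Big(e^{i\lambda s}e^{i\Phi(s,u,L\zeta)+iq(\zeta)}A(\gamma(s),z)+O\big(\sqrt h(1+|u|+|\zeta|)^3\big)\Big)p(\zeta).$$

Let $v$ be the solution of~\eqref{quad} with $v(0,L\zeta)=e^{iq(\zeta)}p(\zeta)$. It satisfies the bounds stated in the proposition. By the kernel formula of appendix~\ref{a:quad}, the main term integrates to $\theta(s)e^{i\lambda s}v(s,u)$, where $\theta$ is a constant multiple of $\det Y(s)^{1/2}A(\gamma(s),z)$. The function $\theta$ has bounded derivatives, and is supported in an interval $I\subset(0,1)$ of length at most $\ell_0$.

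Fix $\chi_0\in C_c^\infty(\{|x'|<r_0\})$ equal to $1$ near $0$. For $\sigma\geq0$, define a function on $M$ by
$$V_\sigma(F(s,x')):=\theta(s-\sigma)\,\chi_0(x')\,e^{i\lambda s}\,v(s,x'/\sqrt h).$$
Let $\epsilon_1:=1/(12+2n)$. On $|u|\leq h^{-\epsilon_1}$, the difference $Sg-V_0$ is $O(h^{1/2-3\epsilon_1}\|p\|_{\Sigma^k})$. Its $L^2(M)$ norm there is therefore $O(h^{n/4+1/4}\|p\|_{\Sigma^k})$. Elsewhere, $Sg$ and $V_0$ both satisfy this $L^2$ bound, by~\eqref{decay} and~\eqref{B1}, if $k=k(d)$ is large. Thus
\begin{equation}\label{init}\|Sg-V_0\|_2\lesssim h^{\frac{n+1}4}\|p\|_{\Sigma^k}.\end{equation}

\subsection{Evolution along the geodesic}

In Fermi coordinates,
$$\Delta=\big(1+\langle K(s)x',x'\rangle+O(|x'|^3)\big)\partial_s^2+\Delta_{x'}+O(|x'|^2)\partial_s\partial_{x'}+O(|x'|^2)\partial_{x'}^2+O(|x'|)\partial_s+O(|x'|)\partial_{x'},$$
uniformly in $s$. Therefore
$$h(\Delta+\lambda^2)V_\sigma=\chi_0e^{i\lambda s}\Big(2i\theta'(s-\sigma)v+\theta(s-\sigma)\big(2i\partial_s+\Delta_u-\langle Ku,u\rangle\big)v\Big)+\mathcal{E}_\sigma .$$
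Each term of $\mathcal{E}_\sigma$ carries a factor $h^{1/2}$ or smaller. After using~\eqref{quad} to eliminate the $s$-derivatives of $v$, each term involves at most seven factors $u_j$ or $\partial_{u_j}$ acting on $v$. By~\eqref{B1}, for $0\leq\sigma\leq\tau$,
$$\|\mathcal{E}_\sigma\|_2\lesssim h^{n/4+1/2}\Lambda^k\|p\|_{\Sigma^k}.$$
The coefficient of $\theta(s-\sigma)$ vanishes by~\eqref{quad}, so
$$\partial_\sigma V_\sigma=\tfrac{ih}2(\Delta+\lambda^2)V_\sigma-\tfrac i2\mathcal{E}_\sigma .$$
Duhamel's formula, the unitarity of $U$ and~\eqref{init} give
$$\|U(\tau)Sg-V_\tau\|_2\lesssim h^{\frac{n+1}4}(1+\tau)\Lambda^k\|p\|_{\Sigma^k}.$$
Finally, $|\langle V_\tau,\psi\rangle|\lesssim\|\psi\|_1\sup_{s\in\tau+I}\|v(s)\|_\infty$. This proves proposition~\ref{p:disp}.\qed

\section{Concentration on few geodesics}\label{s:few}

We prove proposition~\ref{p:few}. The bilinear decomposition below is that of Blair and Sogge~\cite{BS}. The count of tubes is a form of the bush argument~\cite{Bou}.

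Let $E:=\{|\psi|>h^{-n/4}R^{-1/4}\}$. By Chebyshev's inequality and~\eqref{small},
\begin{equation}\label{E}|E|\leq R^{1/2}h^{n/2},\qquad\|\psi\|_{L^2(M\setminus E)}^2\leq R^{-1/8}.\end{equation}
Fix $i$ and $a$. We consider only indices with $z_w$ within $O(\sqrt h)$ of the $z$-support of $A$, since $Se_w=0$ for the others. Let $T_w$ be the set of points $x$ in the $x$-ball of the piece $i$ such that $|\partial_z\varphi(x,z_w)+\xi_w|\leq r$. Define
$$\cH_{i,a}:=\{w:|E\cap T_w|\geq R^{-2n-1}h^{n/2}\}.$$
If $T_w$ is nonempty, then $w$ is admissible, and $T_w$ lies within $O(r)$ of its geodesic $\gamma_w$.

\subsection{The remaining wave packets}

Let $(c_w)$ be supported outside $\cH_{i,a}$, with $\sum|c_w|^2\leq1$, and put $f:=\sum c_wSe_w$. We claim that
\begin{equation}\label{light}\|f\|_{L^2(E)}=o(1).\end{equation}
By duality, this gives $\sum_{w\notin\cH_{i,a}}|\langle\one_E\psi,Se_w\rangle|^2=o(1)$. The corresponding sum for $\one_{M\setminus E}\psi$ is $o(1)$ by~\eqref{E} and the boundedness of $S$. So~\eqref{light} implies part (1) of the proposition.

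For a dyadic cube $Q\subset\R^n$, put $g_Q:=\sum_{z_w\in Q}c_we_w$ and $f_Q:=Sg_Q$. The function $g_Q$ is supported within $O(\sqrt h)$ of $Q$, and $\|g_Q\|_2^2\leq\sum_{z_w\in Q}|c_w|^2$. Write $Q\sim Q'$ if the two cubes have the same side and are not adjacent, but have adjacent or equal parents. A Whitney decomposition of $f^2$, stopped at a dyadic side $r_1\asymp r$, gives
$$|f|^2\lesssim\sum_{\vartheta\geq r_1}\ \sum_{\substack{Q\sim Q'\\\text{side }\vartheta}}|f_Qf_{Q'}|+\sum_{\text{side }r_1}|f_Q|^2 .$$

Each cube is related to $O(1)$ others. By H\"older's inequality, \eqref{bilinear} and~\eqref{E}, the integral of the first sum over $E$ is at most a constant times
$$\lambda^\epsilon\big(|E|\lambda^{n/2}\big)^\nu\sum_{\vartheta\geq r_1}(\vartheta\sqrt\lambda)^{-\nu}\lesssim\lambda^\epsilon R^{-\nu/2},\qquad\nu=\frac2{d+2}.$$
This is $o(1)$ if $\epsilon$ is small.

For the second sum, \eqref{decay} shows that $|Se_w|\lesssim h^{-n/4}\one_{T_w}$, up to tails whose total contribution is $O(h^\infty)$. For a given point $x$ and a given cube $Q$ of side $r_1$, there are $O(R^{2n})$ indices with $z_w\in Q$ and $x\in T_w$. By the Cauchy--Schwarz inequality,
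$$\sum_Q\int_E|f_Q|^2\lesssim R^{2n}h^{-n/2}\sum_w|c_w|^2|E\cap T_w|+O(h^\infty)\lesssim R^{-1}.$$
This proves~\eqref{light}.

\subsection{Counting the geodesics}

Consider the segments $\gamma_w$ with $w\in\cH_{i,a}$, for all $a$ together, extended across the two balls. Measure distances between them by their crossing data on one fixed slice. Let $\Gamma_i$ be a maximal $r$-separated subfamily. Part (2) of the proposition holds by maximality.

Put $\mu:=R^{-3n-1}$. For $\gamma\in\Gamma_i$, the $Cr$-neighbourhood $\mathcal{N}_\gamma$ of $\gamma$ satisfies $|E\cap\mathcal{N}_\gamma|\geq\mu r^n$. If $c$ is small, a ball of radius $c\mu$ meets $\mathcal{N}_\gamma$ in volume at most $\mu r^n/2$. So the pairs $(x,x')\in(E\cap\mathcal{N}_\gamma)^2$ at distance at least $c\mu$ form a set of measure at least $\mu^2r^{2n}/2$.

A geodesic passing within $O(r)$ of two such points has its position near $x$ determined up to $O(r)$, and its direction up to $O(r/\mu)$. Each pair is therefore counted by $O(\mu^{-n})$ members of $\Gamma_i$. It follows that
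$$\#\Gamma_i\cdot\mu^2r^{2n}\lesssim\mu^{-n}|E|^2 .$$
By~\eqref{E}, $|E|\leq r^n$, so $\#\Gamma_i\lesssim R^{(3n+1)(n+2)}\leq R^{4d^2}$. On each slice, a member of $\Gamma_i$ is within $O(r)$ of $O(R^{2n})$ indices. Hence $\#\cH_{i,a}\lesssim R^{5d^2}$, and the proof is complete.\qed

\appendix

\section{Oscillatory integral operators}\label{a:osc}

By~\cite[Lemma~5.1.3]{So} (see also~\cite[\S2]{BS}), there is a Schwartz function $\chi$ with $\chi(0)=1$ such that the kernel of $\cT=\chi(\sqrt{-\Delta}-\lambda)$ is
$$\lambda^{n/2}e^{i\lambda\operatorname{dist}(x,y)}A_\lambda(x,y)+O(\lambda^{-\infty}).$$
The amplitude $A_\lambda$ has uniformly bounded derivatives. It is supported where $\delta_1\leq\operatorname{dist}(x,y)\leq\delta_2$, with $\delta_1>0$ and $\delta_2$ as small as we wish.

The phases of the operators $S$ in~\eqref{slices} satisfy the positive definite Carleson--Sj\"olin condition, uniformly in $a$~\cite[\S2]{BS}. H\"ormander's theorem~\cite{Ho} gives $\|Sg\|_2\lesssim\|g\|_2$.

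We also use the following bilinear estimate, valid when the pieces are small enough. Let $\vartheta\geq\lambda^{-1/2}$, and let $g_1,g_2$ be supported in sets of diameter $O(\vartheta)$ at distance $\asymp\vartheta$ from each other. Then, for every $\epsilon>0$,
\begin{equation}\label{bilinear}\|Sg_1\,Sg_2\|_{L^{(d+2)/d}(M)}\lesssim_\epsilon\lambda^{\epsilon+n\nu/2}(\vartheta\sqrt\lambda)^{-\nu}\|g_1\|_2\|g_2\|_2,\qquad\nu=\frac2{d+2}.\end{equation}
This is the parabolically rescaled form of Lee's theorem~\cite[Theorem~1.1 and \S3]{Lee}. In~\cite[Theorem~2.1 and \S3]{BS}, the $L^{q/2}$ norm is bounded by $\lambda^{n-2d/q}\vartheta^{n-2(d+1)/q}\|g_1\|_2\|g_2\|_2$ for $\frac{2(d+2)}d<q<\frac{2(d+1)}{d-1}$. Letting $q$ approach the lower endpoint gives~\eqref{bilinear}. For $d=2$, it is the classical bilinear $L^2$ estimate of~\cite{Ho}.

\section{Quadratic Hamiltonians}\label{a:quad}

The propagator of~\eqref{quad} is a metaplectic operator associated with $D(s)$; see~\cite[Chapter~4]{Fo}. It conjugates linear combinations of $u_j$ and $\partial_{u_j}$ according to $D(s)$. Hence
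\begin{equation}\label{B1}\|v(s)\|_{\Sigma^k}\lesssim_k\|D(s)\|^k\|v(0)\|_{\Sigma^k}.\end{equation}
On an interval where $Y$ is invertible, its kernel is a unimodular constant times $(2\pi)^{-n/2}|\det Y(s)|^{-1/2}e^{i\Phi(s,u,u')}$, where
\begin{equation}\label{Phi}\Phi(s,u,u')=\tfrac12\langle Y'Y^{-1}u,u\rangle-\langle Y^{-1}u,u'\rangle+\tfrac12\langle Y^{-1}Zu',u'\rangle .\end{equation}
This form is half the index form of the Jacobi field with values $u'$ at time $0$ and $u$ at time $s$. In particular,
\begin{equation}\label{B2}\|v(s)\|_\infty\leq|\det Y(s)|^{-1/2}\|v(0)\|_1 .\end{equation}

Now let $J$ be a Lagrangian solution with orthonormal initial data. There is an orthogonal symplectic matrix $O$ such that $J(s)$ is the upper right block of $D(s)O$. The metaplectic operators associated with such matrices $O$ are uniformly bounded on $\Sigma^n$, which embeds in $L^1$. The kernel formula for $D(s)O$ therefore gives
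\begin{equation}\label{B3}\|v(s)\|_\infty\lesssim|\det J(s)|^{-1/2}\|v(0)\|_{\Sigma^n}.\end{equation}

\end{document}
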